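# SECOND CLASS PARTICLES WITH ARBITRARY RATES: THE HYDRODYNAMIC LIMIT AND THE MOTION FROM A DECREASING SHOCK

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the TASEP with second class particles that advance at rate $\alpha$ and are overtaken at rate $\beta$. For general rates this process is not attractive and has no product equilibria. For all $\alpha,\beta>0$ we prove an almost sure hydrodynamic limit, valid for all times and given by a two-component Hopf–Lax formula. This establishes the system of conservation laws predicted by Cantini and Zahra. We also prove a strong law of large numbers, with an explicit limit law, for one such particle started at a decreasing shock. The case $\alpha=\beta=1$ of this law is the theorem of Mountford and Guiol.

## 1. Introduction

Each site of $\mathbb Z$ carries a first class particle (written 2), a second class particle (1) or a hole (0). Neighboring letters are exchanged according to

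$$20\to02\ \text{ at rate }1,\qquad 10\to01\ \text{ at rate }\alpha,\qquad 21\to12\ \text{ at rate }\beta,$$

where $\alpha,\beta>0$. We denote the configuration at time $t$ by $\eta_t$. The model is the totally asymmetric case of that of Arndt, Heinzel and Rittenberg [2]; see also [9, 13]. We first describe the problem informally, and then state the results in terms of interfaces.

### 1.1. The traffic model

Think of the 2's as cars and of the 1's as trucks. A truck moves into free space at rate $\alpha$, and a car behind it gets past at rate $\beta$. If $\alpha=\beta=1$, the cars do not notice the trucks and the process is a coupling of two ordinary TASEPs. For other rates the trucks act on the traffic around them. Two questions are natural.

(a) *How do the densities evolve on the Euler scale?* For attractive systems with one conservation law this is well understood [3, 16, 17, 18]. With two conservation laws, the published methods need product equilibria, which here means $\alpha+\beta=1$. The relative entropy method then applies until the first shock [20]. Fritz and Tóth [12] went beyond shocks for $\alpha=\beta=1/2$, after adding a stirring whose rate diverges with the size of the system, and they left uniqueness of the limit open.

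For general rates, Cantini [5] computed the stationary currents by the Bethe ansatz. Cantini and Zahra [6] analyzed the resulting equations, taking the almost sure hydrodynamic limit as a working hypothesis. We prove this hypothesis.

(b) *Does a single truck started at a decreasing shock have an asymptotic speed?* For $\alpha=\beta=1$, Ferrari and Kipnis [10] proved convergence in law, and Mountford and Guiol [14] proved almost sure convergence. See [8, 11] for other approaches and [1] for the partially asymmetric process. Cantini and Zahra [7] studied general rates and obtained the law of the speed under conditions on the parameters. We prove almost sure convergence, and find the law, for all rates.

### 1.2. The interface setting

**1.2.1. Heights and currents.** For $k=0,1,2$, define $n_k(t,x)$ by $n_k(0,0)=0$ and

$$n_k(t,x)-n_k(t,x-1)=\mathbf 1\{\eta_t(x)=k\}.$$

The height $n_k(t,x)$ decreases (increases) by one when a letter $k$ crosses the bond $(x,x+1)$ to the right (left). Thus $n_0+n_1+n_2=x$.

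For a density vector $u=(u_0,u_1,u_2)$, let $z\in\,]0,\beta\wedge1[$ and $\zeta\in\,](1-\alpha)^+,1[$ solve

$$\frac{u_2}{z}-\frac{u_1}{\beta-z}-\frac{u_0}{1-z}=0,\qquad \frac{u_2}{\zeta}+\frac{u_1}{\zeta-1+\alpha}-\frac{u_0}{1-\zeta}=0. \tag{1}$$

By monotonicity each equation has at most one root, and it has one if all $u_k>0$. When both roots exist, the currents of [5, 6] are

$$J_2=z\zeta+vu_2,\qquad J_1=vu_1,\qquad J_0=-(1-z)(1-\zeta)+vu_0,\qquad v=1-z-\zeta. \tag{2}$$

For $a,b,c\ge0$ put

$$\Gamma(a,c)=\inf_{0<z<1}\Big\{\frac az+\frac c{1-z}\Big\}=(\sqrt a+\sqrt c)^2,$$

$$\Gamma^-(a,b,c)=\inf_{0<z<\beta\wedge1}\Big\{\frac az+\frac b{\beta-z}+\frac c{1-z}\Big\},$$

$$\Gamma^+(a,b,c)=\inf_{(1-\alpha)^+<z<1}\Big\{\frac az+\frac b{z-1+\alpha}+\frac c{1-z}\Big\}.$$

Given initial heights $g=(g_0,g_1,g_2)$ and a vector $m\in\mathbb R^3$, we write

$$a(y)=g_2(y)-m_2,\qquad b(y)=m_1-g_1(y),\qquad c(y)=m_0-g_0(y), \tag{3}$$

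and we abbreviate $\Gamma(y;m)=\Gamma(a(y),c(y))$ and $\Gamma^\pm(y;m)=\Gamma^\pm(a(y),|b(y)|,c(y))$.

**1.2.2. The results.** Take a sequence of processes, coupled in any way, and let $h^N(t,x)=N^{-1}n^N(Nt,[Nx])$. Let $\Sigma_N$ be the set of initial positions of the 1's, divided by $N$. We assume that $h^N(0,\cdot)\to g$ locally uniformly, and that $\Sigma_N$ converges to a closed set $\Sigma$. The latter means that every point of $\Sigma$ is a limit of points of $\Sigma_N$, and that every limit point of the sets $\Sigma_N$ lies in $\Sigma$. It holds automatically, with $\Sigma=\mathbb R$, when $g_1$ is strictly increasing. We also assume:

**(H)** If $\beta>1$, then $g_0$ is strictly increasing. If $\alpha>1$, then $g_2$ is strictly increasing.

For $\alpha,\beta\le1$, condition (H) is empty.

**THEOREM 1.** *Let $\alpha,\beta>0$.*

(i) *Almost surely $h^N$ converges, locally uniformly on $[0,\infty[\,\times\mathbb R$, to a deterministic Lipschitz function $h$ that depends only on $g$ and $\Sigma$.*

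(ii) *If all the $g_k$ are strictly increasing, then $h(t,x)$ is the unique vector $m=(g_0(y_0),g_1(y_1),g_2(y_2))$ with $y_2\le y_1\le y_0$ and $m_0+m_1+m_2=x$ such that*

$$\max_{y_2\le y\le y_1}\Gamma^-(y;m)=\max_{y_1\le y\le y_0}\Gamma^+(y;m)=t. \tag{4}$$

(iii) *If the initial densities $g_k'$ are locally bounded away from zero, then the roots in* (1) *exist a.e. for $u=\partial_xh$, and $\partial_th=-J(u)$ a.e. Thus $u$ is a global weak solution of*

$$\partial_tu+\partial_xJ(u)=0,\qquad u(0,\cdot)=g'.$$

For general data the limit is characterized in Section 3. It does depend on $\Sigma$: one truck can change the macroscopic profile, as we show at the end of Section 4.

Now let $0\le\rho<\lambda\le1$. Put a single 1 at the origin. Independently, let every other site $x$ carry a 2 with probability $\lambda$ if $x<0$ and with probability $\rho$ if $x>0$, and a hole otherwise. Let $X(t)$ be the position of the 1, and set

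$$\lambda'=\lambda\wedge\beta,\qquad \rho'=\rho\vee(1-\alpha).$$

**THEOREM 2.** *As $t\to\infty$, $X(t)/t$ converges almost surely to a limit $U$.*

(i) *If $\lambda'\le\rho'$, then $U=1-\lambda'-\rho'$.*

(ii) *If $\rho'<\lambda'$, then for $\rho'<z<\lambda'$,*

$$\mathbb P(U>1-2z)=\varphi(z):=\mathbb P\Big(\frac{E_1}{\beta-z}+\frac{B_1E_2}{\lambda-z}>\frac{E_3}{z-1+\alpha}+\frac{B_2E_4}{z-\rho}\Big). \tag{5}$$

*Here the $E_i$ are exponential with mean 1, the variables $B_1,B_2$ are Bernoulli with means $(1-\lambda)/(1-z)$ and $\rho/z$, and all six are independent. The law of $U$ is carried by $]1-2\lambda',1-2\rho'[$, except for an atom at $\alpha$ when $\rho=0$ and $\alpha>1$, and an atom at $-\beta$ when $\lambda=1$ and $\beta>1$.*

For example, let $\lambda=1$, $\rho=0$ and $\alpha+\beta>1$, and let $Z$ be uniform on $[1-\alpha,\beta]$. Then $U$ is distributed as the variable equal to $1-2Z$ if $0\le Z\le1$, to $\alpha$ if $Z<0$, and to $-\beta$ if $Z>1$.

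**1.2.3. Strategy of the proof.** The argument of [14] combines Seppäläinen's variational formula [18] with concentration for last passage times. That formula comes from attractiveness, so we need a replacement.

Suppress the exchanges $10\to01$. What remains is a series of queues, in which the 2's are the customers and the 0's and 1's are servers of rates $1$ and $\beta$. A suppressed exchange would interchange two consecutive servers with no customer between them. By a theorem of Weber [21], such an interchange does not affect the law of the output. Hence certain martingales of the queueing system are also martingales of the true process.

Applying this to suitable parts of the configuration, we bound the time at which given heights can be observed, from above and from below, by last passage times. A symmetry gives a second family of bounds. A deterministic comparison argument then shows that the two families determine the heights.

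For Theorem 2 we add a coupling based on Burke's property, as used in [4]. The idea of reading the speed from the maxima of two random walks is due to Cator and Pimentel [8].

**1.2.4. The last passage percolation problem.** Let $G(a,b,c)$ be the last passage time between opposite corners of an array of independent exponential weights. The array has $a$ rows, and $b$ columns of rate $\beta$ followed by $c$ columns of rate $1$.

Given a size $L$, call an event *negligible* if its probability is at most $\exp(-L^\kappa)$ for some $\kappa>0$ and all large $L$, uniformly in the other integer parameters and in the initial configuration. A union of polynomially many such events is negligible. The following estimate is standard; the variational form of the limit goes back to [19].

**LEMMA 3.** *Fix $\varepsilon>0$ and let $a,b,c\le L$. The following events are negligible:*

- *$|G(a,0,c)-\Gamma(a,c)|>\varepsilon L$, for $a,c\ge1$;*
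- *$G(a,b,c)>\Gamma^-(a,b,c)+\varepsilon L$;*
- *$G(a,b,c)<\Gamma^-(a,b,c)-\varepsilon L$, for $a,b\ge1$ and $c\ge\mathbf 1\{\beta>1\}$.*

PROOF. The first assertion is Rost's theorem [17] in the quantitative form of [14, Proposition 3]. Rectangles that are small compared with $\varepsilon L$ are handled by monotonicity. Next,

$$\Gamma^-(a,b,c)=\max_{0\le k\le a}\big\{\beta^{-1}\Gamma(k,b)+\Gamma(a-k,c)\big\}. \tag{6}$$

Indeed $\beta^{-1}\Gamma(k,b)=\inf_{0<z<\beta}\{k/z+b/(\beta-z)\}$, which gives "$\ge$". If $a,b,c>0$ and $z$ is the minimizer for $\Gamma^-$, equality holds at $k=bz^2/(\beta-z)^2$. The other cases follow by decreasing limits. In particular $\Gamma^-$ is continuous.

If $b,c\ge1$, decompose a path according to the row in which it enters the second block of columns, and use the first assertion and (6). If $c=0$ and $\beta\le1$, use $\Gamma^-(a,b,0)=\beta^{-1}\Gamma(a,b)$. The remaining upper bounds follow by adding a column. $\square$

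### 1.3. Organization of the paper

Section 2 contains the microscopic variational bounds. Theorem 1 is proved in Section 3 and Theorem 2 in Section 4.

By *symmetry* we mean reflecting space while exchanging $0\leftrightarrow2$ and $\alpha\leftrightarrow\beta$. This preserves the model. It exchanges $a\leftrightarrow c$, $b\leftrightarrow-b$, $z\leftrightarrow1-z$ and $\Gamma^-\leftrightarrow\Gamma^+$.

Let $V=\max(1,\alpha,\beta)$. We use the usual Poisson bounds. Outside a probability exponentially small in $t$, up to time $t$ a given bond is used at most $2Vt$ times, and a given letter, or the influence of a boundary, travels at most $2Vt$ sites.

## 2. Large deviation bounds

In this section the process runs on $\{1,\dots,L\}$ with closed ends, from an arbitrary word. We let $n_k(t,x)$ be the number of letters $k$ at sites $\le x$, and we use (3) with $g=n(0,\cdot)$. A vector $m=n(t,x)$ is called a *cut at time $t$*. It is *proper* if at time $t$ there is a 2 at a site $\le x$ and a 0 at a site $>x$. Our aim is the following result.

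**PROPOSITION 4.** *Fix $\varepsilon>0$. Outside a negligible event, the following hold for every $t\ge0$ and every proper cut $m$ at time $t$.*

(a) *For every $y$,*

$$\begin{aligned}
\Gamma(y;m)&\le t+\varepsilon L&&\text{if } a(y)\ge1,\ c(y)\ge1,\\
\Gamma^-(y;m)&\le t+\varepsilon L&&\text{if } a(y)\ge1,\ b(y)\ge1,\ c(y)\ge\mathbf 1\{\beta>1\},\\
\Gamma^+(y;m)&\le t+\varepsilon L&&\text{if } c(y)\ge1,\ b(y)\le-1,\ a(y)\ge\mathbf 1\{\alpha>1\}.
\end{aligned}$$

(b) *Among the points $y$ with $a(y),c(y)\ge0$, there is one with $b(y)\ge0$ and $\Gamma^-(y;m)\ge t-\varepsilon L$, and there is one with $b(y)\le0$ and $\Gamma^+(y;m)\ge t-\varepsilon L$.*

(c) *Among the same points there is one with $\Gamma^*(y;m)\ge t-\varepsilon L$. Here $\Gamma^*$ means $\Gamma^-$, $\Gamma$ or $\Gamma^+$ according as $b(y)$ is positive, zero or negative.*

Call the 0's and 1's *servers*. The *frozen* dynamics allows only the moves $20\to02$ and $21\to12$. A word is *sorted* if no 2 stands to the left of a server. Let $T(w)$ be the time the frozen dynamics takes to sort a finite word $w$, and put

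$$F_t(w)=\mathbb P(T(w)\le t).$$

Give each pair formed by a 2 and a server to its right an independent exponential weight, with the rate of that server. As for the TASEP, $T(w)$ is the largest weight of a monotone chain of such pairs. Equivalently, it is the maximum over $y$ of the passage time across the rectangle formed by the 2's at sites $\le y$ and the servers at sites $>y$.

**LEMMA 5.** *$F_t(w)$ does not decrease when a letter is deleted or a frozen move is made. It is unchanged when two adjacent servers are exchanged.*

The last statement is Weber's theorem [21]. We include a short proof, related to the intertwining in [15].

PROOF. A deletion or a frozen move only removes pairs, which proves the first statement.

For the second, number the servers from the left. Let $x_i$ be the number of 2's to the right of server $i$, and let $x_0$ be the total number of 2's. Then $x_i$ increases by one, at the rate of server $i$, whenever $x_i<x_{i-1}$.

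Fix servers $i$ and $i+1$, with rates $\mu$ and $\nu$, and display only the coordinates $(j,k)=(x_i,x_{i+1})$. Let $\mathcal L'$ be the part of the generator that moves the other coordinates. Its rates do not depend on $j$. Put

$$D(k,k)=F_t(k,k),\qquad D(j,k)=\mu^{j-k}\big[F_t(j,k)-F_t(j-1,k)\big]\quad(j>k).$$

The backward equation for $F_t$ gives

$$\partial_tD(k,k)=\mathcal L'D(k,k)+\mathbf 1\{k<x_{i-1}\}D(k+1,k)$$

and, for $j>k$,

$$\begin{aligned}\partial_tD(j,k)={}&\mathcal L'D(j,k)+\mathbf 1\{j<x_{i-1}\}D(j+1,k)-(\mu+\nu)D(j,k)\\&+\mu\nu\big[D(j,k+1)-\mathbf 1\{j=k+1\}D(k,k)\big].\end{aligned}$$

Being sorted depends only on the last coordinate, so at time zero $D(j,k)=0$ for $j>k$. This finite linear system and its initial condition are therefore symmetric in $(\mu,\nu)$, and so is its solution. The two servers are adjacent exactly when $j=k$, and then $D=F_t$. $\square$

PROOF OF PROPOSITION 4. There are at most $(L+1)^3$ possible vectors $m$, so we may fix one. Letters of the same kind keep their order. Let $S$ be the set consisting of the $m_k$ leftmost letters $k$, for $k=0,1,2$. Then $m$ is a cut exactly when all of $S$ lies to the left of all the other letters.

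*Proof of* (a). Fix $y$ and consider the second line. Mark the $a(y)$ letters 2 outside $S$ that start at sites $\le y$. Mark also the $b(y)$ letters 1 and the $c(y)$ letters 0 of $S$ that start at sites $>y$. Let $w_s$ be the word formed by the marked letters at time $s$.

This word changes in two ways. It makes a frozen move, at the frozen rate, when the two letters involved are adjacent in $\eta_s$. It also undergoes exchanges of adjacent servers. By Lemma 5 the latter leave $F$ unchanged, and the frozen moves that are blocked could only have increased $F$. Hence $F_{t-s}(w_s)$, $0\le s\le t$, is a supermartingale, and

$$\mathbb P(w_t\text{ is sorted})\le F_t(w_0)=\mathbb P\big(G(a(y),b(y),c(y))\le t\big).$$

The equality uses Lemma 5 to reorder the servers. If $m$ is a cut at some time $\le t$, then $w_t$ is sorted. Lemma 3 now gives the second line. For the first line, mark no 1's. The third follows by symmetry.

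*Proof of* (b). Let $P$ be the rightmost 2 of $S$. Let $Q_0$ be the leftmost 0 outside $S$, and let $Q_1$ be the leftmost 1 outside $S$, if there is one. Let $Q(s)$ be whichever of $Q_0,Q_1$ is further left at time $s$. Let $\tau$ be the first time at which $P$ is to the right of $Q(\cdot)$. The vector $m$ can be a cut only before $\tau$, so we may assume $\tau>0$.

For $s<\tau$, let $w_s$ be the portion of $\eta_s$ from $P$ to $Q(s)$ inclusive, followed by those 0's of $S\cup\{Q_0\}$ that lie to the right of $Q(s)$. For $s\ge\tau$, let $w_s$ be the empty word. Then $w_s$ is sorted if and only if $s\ge\tau$. Its transitions are as follows.

- Every frozen move of $w_s$ lies within the portion from $P$ to $Q(s)$, so it occurs at its full rate. If it involves $P$ or $Q(s)$, it is followed by deletions.
- Two adjacent servers of the portion may be exchanged. If a 1 passes $Q(s)=Q_0$, it is then deleted.
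- If $Q(s)=Q_1$, it may pass a 0 on its right. That 0 belongs to $S\cup\{Q_0\}$, so in $w_s$ this exchanges $Q_1$ with the first appended letter. If that letter is $Q_0$, then $Q_1$ is deleted afterwards.

No letter can pass $P$ from the left, so the list is complete. By Lemma 5, $F_{t-s}(w_s)$ is now a submartingale. Therefore

$$\mathbb P(\tau>t)\le\mathbb P(T(w_0)>t).$$

The time $T(w_0)$ is a maximum of passage times across rectangles, indexed by the bonds $y$ between $P$ and $Q(0)$. At these bonds $a(y),b(y),c(y)\ge0$. The rectangle has $a(y)+1$ rows, at most $b(y)+1$ columns of rate $\beta$, and $c(y)+1$ columns of rate $1$. Lemmas 5 and 3, with the continuity and homogeneity of $\Gamma^-$, give the first assertion of (b). The second follows by symmetry.

*Proof of* (c). A 2 and a 0 that become adjacent in this order stay adjacent until they are exchanged. We may thus construct the process from i.i.d. exponential waiting times indexed by such pairs. We work on the event that (b) holds for all cuts and that the first estimate of Lemma 3 holds for all rectangles of these waiting times, both with $\varepsilon/3$.

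Let $R$ be the rightmost 1 of $S$, if there is one. Suppose that $P$ is to the left of $R$ at time $t$. The cut just left of $R$ is then proper and equals $(m_0',m_1-1,m_2)$ with $m_0'\le m_0$. Applying (b) to it gives a point $y$ with $b(y)\ge1$, and (c) follows by monotonicity of $\Gamma^-$. The case where $Q_0$ is to the right of $Q_1$ is symmetric.

Otherwise there is no 1 between $P$ and $Q_0$ at time $t$, and that stretch contains an adjacent pair 20. Go back to the time at which this pair became adjacent. If this happened through another exchange $20\to02$, repeat with the pair exchanged. We end with a pair that became adjacent at a time $s$, where either $s=0$ or the exchange at time $s$ involved a 1. All these pairs have exactly $m_1$ letters 1 on their left.

Let $m'$ be the cut through the last pair at time $s$. Then $m_1'=m_1$, $m_2'\ge m_2$ and $m_0'\le m_0$. The pairs form a monotone chain, so

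$$t\le s+\Gamma(m_2'-m_2,\,m_0-m_0')+2\varepsilon L/3.$$

If $s=0$, take for $y$ the bond of the last pair; there $b(y)=0$. If at time $s$ the 2 of the last pair passed $R$, apply (b) to the cut between these two letters just before $s$. This cut is $(m_0',m_1-1,m_2')$ and is proper. We obtain $y$ with $b(y)\ge1$, and we conclude by

$$\Gamma^-(a,b,c)+\Gamma(a',c')\le\Gamma^-(a+a',b,c+c').$$

The remaining case, in which $Q_1$ passed the 0, is symmetric. $\square$

## 3. Hydrodynamic consequences

Fix a compact set of points $(t,x)$ and then a large $K$. Restrict the initial configuration to $[-KN,KN]$, add a 2 at the left end and a 0 at the right end, and close the ends. By the Poisson bounds, almost surely for large $N$ this does not change $h^N$ on the compact set, and the corresponding cuts are proper.

Avoiding countably many values of $K$, we may assume that $\Sigma_N\cap[-K,K]$ converges to $\Sigma\cap[-K,K]$, which we again call $\Sigma$. Below, $y$ ranges over $[-K,K]$. Note that (3) does not depend on the normalization of the heights.

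Call $(m,\ell,r)$ a *solution at time $t$* if it satisfies the following four conditions.

**(S1)** $\ell\in\Sigma\cup\{-\infty\}$, $r\in\Sigma\cup\{+\infty\}$, $\ell\le r$, and $]\ell,r[$ does not meet $\Sigma$. Moreover $g_1(y)=m_1$ for $\ell\le y\le r$, $m_0\ge g_0(\ell)$ if $\ell$ is finite, and $m_2\le g_2(r)$ if $r$ is finite.

**(S2)** For every $y$:

- $\Gamma(y;m)\le t$ if $a(y),c(y)>0$;
- $\Gamma^-(y;m)\le t$ if $y\le\ell$, $a(y)>0$, and either $c(y)>0$ or $\beta\le1$;
- $\Gamma^+(y;m)\le t$ if $y\ge r$, $c(y)>0$, and either $a(y)>0$ or $\alpha\le1$.

**(S3)** Among the points with $a(y),c(y)\ge0$, one has $y\le r$ and $\Gamma^-(y;m)\ge t$, and one has $y\ge\ell$ and $\Gamma^+(y;m)\ge t$.

**(S4)** Some point with $a(y),c(y)\ge0$ has $\Gamma(y;m)\ge t$, or has $y\le\ell$ and $\Gamma^-(y;m)\ge t$, or has $y\ge r$ and $\Gamma^+(y;m)\ge t$.

**LEMMA 6.** *Almost surely the following holds. If $(t_N,x_N)\to(t,x)$ in the compact set and $h^N(t_N,x_N)\to m$ along a subsequence, then $m_0+m_1+m_2=x$, and $(m,\ell,r)$ is a solution at time $t$ for some $\ell,r$.*

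PROOF. By the Borel–Cantelli lemma, almost surely the conclusions of Proposition 4 hold for every $\varepsilon>0$ and all large $N$. Let $\ell_N$ and $r_N$ be the initial positions of the last 1 to the left of the cut and of the first 1 to its right, with the values $-\infty$ and $+\infty$ if there is none. Pass to a subsequence along which $\ell_N/N\to\ell$ and $r_N/N\to r$.

A 0 that starts to the left of a 1 stays there, and so does a 2 that starts to the right of a 1. This gives (S1). At the microscopic level, $b(y)\ge1$ is equivalent to $y<\ell_N$, and $b(y)\ge0$ is equivalent to $y<r_N$. So parts (a), (b) and (c) of Proposition 4 give (S2), (S3) and (S4) in the limit. $\square$

**LEMMA 7.** *If $(m,\ell,r)$ and $(m',\ell',r')$ are solutions at time $t$ and $\sum_km_k=\sum_km_k'$, then $m=m'$.*

PROOF. Suppose that $\delta=m-m'\ne0$. We write $a',b',c'$ for (3) with $m'$. Each of $\Gamma,\Gamma^\pm$ is nondecreasing in its arguments and strictly increasing in $a$ and $c$.

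*Case 1: $\ell<r'$ and $\ell'<r$.* By (S1), $\ell=\ell'$ and $r=r'$, so $\delta_1=0$. We may assume $\delta_0=-\delta_2>0$. Take the point given by (S4) for $m'$. Passing from $m'$ to $m$ increases both $a$ and $c$ there by $\delta_0$. This contradicts (S2) for $m$.

*Case 2: otherwise.* We may assume $r'\le\ell$. Then both numbers are finite, and $\delta_1=g_1(\ell)-g_1(r')\ge0$. Hence $\delta_2<0$ or $\delta_0<0$. By (S3) choose $y\le r'$ and $\tilde y\ge\ell$ with

$$a'(y),c'(y)\ge0,\quad\Gamma^-(y;m')\ge t,\qquad a(\tilde y),c(\tilde y)\ge0,\quad\Gamma^+(\tilde y;m)\ge t.$$

Suppose that $\delta_2<0$. Then $a(y)>0$, and $c(y)\ge g_0(\ell)-g_0(r')\ge0$ by (S1). If $\beta>1$ we even have $c(y)>0$. This follows from (H) when $r'<\ell$. When $r'=\ell$ we have $\delta_1=0$, and so $c(y)\ge\delta_0>0$. Thus (S2) applies to $m$ at $y$. Together with the symmetric argument, this shows that

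$$\delta_2<0\ \Rightarrow\ \Gamma^-(y;m)\le\Gamma^-(y;m'),\qquad \delta_0<0\ \Rightarrow\ \Gamma^+(\tilde y;m')\le\Gamma^+(\tilde y;m). \tag{8}$$

If $\delta_2<0\le\delta_0$, the first inequality contradicts strict monotonicity. If $\delta_0<0\le\delta_2$, the second does.

There remains the case $\delta_0,\delta_2<0<\delta_1$. Put $f(z;y,m)=a(y)/z+c(y)/(1-z)$. We have

$$f(z;y,m)-f(z;y,m')=\frac{|\delta_2|}z-\frac{|\delta_0|}{1-z},$$

$$f(z;\tilde y,m)-f(z;y,m)=\frac{g_2(\tilde y)-g_2(y)}z-\frac{g_0(\tilde y)-g_0(y)}{1-z}.$$

Both differences are nonincreasing in $z$. The first does not depend on $y$, and the second does not depend on $m$. Take $z\in\,]0,\beta\wedge1[$ and $\zeta\in\,](1-\alpha)^+,1[$. Using the first difference if $z\le\zeta$, and the second if $z>\zeta$, we obtain

$$f(z;y,m)+f(\zeta;\tilde y,m')\ge f(z\wedge\zeta;y,m')+f(z\vee\zeta;\tilde y,m).$$

Also $|b(y)|=|b'(y)|+\delta_1$ and $|b'(\tilde y)|=|b(\tilde y)|+\delta_1$, so

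$$\frac{|b(y)|}{\beta-z}+\frac{|b'(\tilde y)|}{\zeta-1+\alpha}\ge\frac{|b'(y)|}{\beta-(z\wedge\zeta)}+\frac{|b(\tilde y)|}{(z\vee\zeta)-1+\alpha}+\frac{\delta_1}\beta.$$

The point $z\wedge\zeta$ is admissible for $\Gamma^-$, and $z\vee\zeta$ is admissible for $\Gamma^+$. Adding the two inequalities and taking infima gives

$$\Gamma^-(y;m)+\Gamma^+(\tilde y;m')\ge\Gamma^-(y;m')+\Gamma^+(\tilde y;m)+\delta_1/\beta.$$

This contradicts (8). $\square$

PROOF OF THEOREM 1. (i) By Lemmas 6 and 7, almost surely $h^N(t_N,x_N)$ converges whenever $(t_N,x_N)\to(t,x)$. The limit $h(t,x)$ is the unique solution at time $t$ whose coordinates add up to $x$. This gives uniform convergence on the compact set, which was arbitrary. The Poisson bounds show that $h$ is Lipschitz.

(ii) Letters travel at bounded speed, so $m=h(t,x)$ has the form $m_k=g_k(y_k)$ with $|y_k-x|\le2Vt$. Condition (S1) gives $\ell=r=y_1$ and $y_2\le y_1\le y_0$. By (S2) and continuity,

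$$\Gamma(y;m)\le t\qquad\text{for }y_2\le y\le y_0. \tag{9}$$

By (S3), both maxima in (4) are at least $t$. If $y_2<y_1$, the first is at most $t$ by (S2) and continuity. If $y_2=y_1$, it equals $c(y_2)=\Gamma(y_2;m)\le t$. The second maximum is symmetric.

Conversely, any vector as in (ii) satisfies, with $\ell=r=y_1$ and $K$ large, all the conditions used in Case 2 of Lemma 7. This proves uniqueness.

(iii) Let $h$ be differentiable at $(t,x)$ with $t>0$. Put $m=h(t,x)$, $u=\partial_xh$ and $j=-\partial_th$. We claim that (1) has roots $z,\zeta$, and that

$$\frac{j_2}z-\frac{j_1}{\beta-z}-\frac{j_0}{1-z}=1,\qquad\frac{j_2}\zeta+\frac{j_1}{\zeta-1+\alpha}-\frac{j_0}{1-\zeta}=1. \tag{10}$$

This suffices. The vector $J(u)$ of (2) also solves (10). The two linear forms in (10) are independent, so by (1) their common kernel is spanned by $u$. The coordinates of $j$ and of $J(u)$ add up to $0$, and those of $u$ add up to $1$. Hence $j=J(u)$.

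Let $\gamma>0$ be a lower bound for the initial densities on $[-K,K]$. Since $t>0$, we have $y_2<y_0$. Note that

$$\Gamma^-(a,b,c)\ge\Gamma(a,c)+b/\beta\ge c+b/\beta+2\sqrt{ac},\qquad \Gamma^-(0,b,c)=c+b/\beta. \tag{11}$$

As $y$ moves from $y_2$ to $y_2+s$, the quantity $a$ grows from $0$ to at least $\gamma s$, while $b$ and $c$ change by at most $s$. So (9) forces $c(y_2)<t$, and then (4) forces $y_2<y_1$. For the same reason, the first maximum in (4) is not attained at $y_2$. Symmetrically $y_1<y_0$, and the second maximum is not attained at $y_0$.

Suppose that both maxima are attained at interior points, and let $y\in\,]y_2,y_1[$ be a maximizer for the first. The function

$$(t',x')\mapsto\Gamma^-(y;h(t',x'))-t'$$

is nonpositive near $(t,x)$ and vanishes at $(t,x)$. At $y$ all of $a,b,c$ are positive, so $\Gamma^-$ is smooth there, with an interior minimizer $z$. Setting the derivatives in $x'$ and $t'$ equal to zero gives the first equations of (1) and (10). The second ones come from $\Gamma^+$.

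Otherwise, by symmetry, we may suppose that $\Gamma^-(y_1;m)=t$. Let $z_s$ be the minimizer for $\Gamma^-(y_1-s;m)$. It stays away from $0$ and $1$ as $s\downarrow0$, and

$$t\ge\Gamma^-(y_1-s;m)\ge t-Cs+\frac{\gamma s}{\beta-z_s}.$$

So $z_s$ also stays away from $\beta$. Its limit points are thus interior minimizers of the convex function $f(\cdot\,;y_1,m)$, which shows that the minimizer $z_0$ of this function on $]0,1[$ is smaller than $\beta$. Consequently $\Gamma(y_1;m)=t$. Since $\Gamma^+\ge\Gamma$, also $\Gamma^+(y_1;m)=t$, and by symmetry $z_0>1-\alpha$.

Keep $y_1$ fixed. By (9), the function $\Gamma(y_1;h(t',x'))-t'$ has a local maximum at $(t,x)$, so its gradient vanishes there. By (4) and (11), near $(t,x)$,

$$\beta^{-1}\big(h_1(t',x')-m_1\big)^+\le t'-\Gamma(y_1;h(t',x')).$$

Hence $u_1=j_1=0$. The vanishing of the gradient now gives (1) and (10) with $z=\zeta=z_0$. $\square$

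**REMARK.** The solution has no expansion shocks. Apply Proposition 4(b) from an earlier time $s$, in a window of size proportional to $t-s$. We get $y$ with $|y-x|\le C(t-s)$ and

$$t-s\le\Gamma^-\big(h_2(s,y)-h_2(t,x),\ h_1(t,x)-h_1(s,y),\ h_0(t,x)-h_0(s,y)\big).$$

Suppose that the segment from $(s,y)$ to $(t,x)$, of speed $\sigma$, lies in the closure of a region where $u$ is constant. By (1) and (10), the infimum defining $\Gamma^-$ is then attained at $z(u)$. The first order condition reads

$$\frac{J_2-\sigma u_2}{z^2}+\frac{J_1-\sigma u_1}{(\beta-z)^2}+\frac{J_0-\sigma u_0}{(1-z)^2}=0,$$

which says that $\sigma$ is the characteristic speed associated with $z$ in [6]. So at a jump between constant states, the characteristics of this family cannot leave the jump on both sides. The same holds for the other family.

## 4. The a.s. convergence of the speed

We now work in the setting of Theorem 2. By the Poisson bounds it is enough to consider integer times. We apply Proposition 4 in the window $[-Kt,Kt]$, closed as in Section 3. By the Borel–Cantelli lemma, almost surely its conclusions hold at time $t$ with errors $o(t)$, uniformly for the cuts at $|x|\le Kt/2$. Here $K$ is any sufficiently large constant.

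Put

$$H_z(t,x)=\frac{n_2(t,x)}z-\frac{n_0(t,x)}{1-z}.$$

For the cut at $(t,x)$,

$$\frac{a(y)}z+\frac{c(y)}{1-z}=H_z(0,y)-H_z(t,x). \tag{12}$$

By the law of large numbers, $z(1-z)H_z(0,y)/y$ tends to $\lambda-z$ as $y\to-\infty$, and to $\rho-z$ as $y\to+\infty$.

Let $i(t)$ be the number of 2's that have passed the 1, and let $j(t)$ be the number of 0's that it has passed. Then $X=j-i$. The cuts on either side of the 1 have $n_2=-i$ and $n_0=j$.

**LEMMA 8.** *Almost surely one of the following holds.*

1. *Every limit point $(p,q)$ of $(i(t),j(t))/t$ satisfies, with $f(z)=p/z+q/(1-z)$,*
$$\inf_{0<z<\lambda'}f(z)=\inf_{\rho'<z<1}f(z)=1. \tag{13}$$
2. *$\rho'=0$, $i\equiv0$ and $X(t)/t\to\alpha$.*
3. *$\lambda'=1$, $j\equiv0$ and $X(t)/t\to-\beta$.*

PROOF. For the cut just left of the 1, the condition $b(y)\ge0$ means $y<0$. If $z<\lambda'$, then $H_z(0,\cdot)$ is bounded above on that half-line. So Proposition 4(b) and (12) show that the first infimum is at least $1$. By symmetry, so is the second. In particular $(p,q)\ne0$. Let $z_0=\sqrt p/(\sqrt p+\sqrt q)$ be the minimizer of $f$ on $[0,1]$.

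For the reverse bound on the first infimum, use Proposition 4(a) for the cut just right of the 1. There $b(y)=1$ for $y<0$.

- If $\lambda<\beta$ and $\lambda<z_0$, choose $\theta<0$ so that $(p+\lambda\theta)/z+(q-(1-\lambda)\theta)/(1-z)$ has positive numerators and is minimal at $z=\lambda$. The minimum equals $f(\lambda)$. Taking $y=[\theta t]$ gives $f(\lambda)\le1$.
- Otherwise the infimum equals $\Gamma^-(p,0,q)$. Taking $y=-1$ shows that it is at most $1$, provided that eventually $i\ge1$ and $j\ge\mathbf 1\{\beta>1\}$.

With the symmetric argument, this proves (13) unless $i\equiv0$ or $j\equiv0$.

Suppose that $j\equiv0$. Then $q=0$ and $z_0=1$, and the second infimum gives $p\ge1$. If $\lambda'<1$, one of the two bounds above still applies and gives $p/\lambda'\le1$, a contradiction. So $\lambda'=1$. The 1 then always has a 2 on its left, and it moves left at the times of a Poisson process of rate $\beta$. The case $i\equiv0$ is symmetric. $\square$

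Assume now that $\rho'<\lambda'$, and fix $z\in\,]\rho',\lambda'[$. Reading the configuration from left to right, we build a path whose steps have independent exponential lengths:

- a 2 gives an up step of rate $z$;
- a 0 gives a down step of rate $1-z$;
- the 1 gives a down step of rate $\beta-z$, followed by an up step of rate $z-1+\alpha$.

The path tends to $-\infty$ in both directions and has a unique highest point. Its peaks are exactly the pairs 20, 21 and 10. At these peaks the two rates add up to $1$, $\beta$ and $\alpha$, respectively.

**LEMMA 9.** *The process can be coupled with a moving path so that, given $(\eta_s)_{s\le t}$, the path at time $t$ has the law just described for $\eta_t$, and the highest point stays forever on the same side of the 1.*

PROOF. Lower every peak at unit speed, so that its two steps shrink. When one of them vanishes, let $I$ and $I'$ be the remaining lengths of the up and down steps. Replace the peak by a down step of length $I'+\omega$ followed by an up step of length $I+\omega$. Here $\omega$ is a new exponential variable whose rate is the sum of the two rates.

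If the peak was a pair 21, then also exchange the two consecutive up steps that result, so that the path reads 12. For a pair 10, exchange the two consecutive down steps. An initial peak 20 whose steps both exceed $t$ does not flip before time $t$, so the construction reduces to finite systems.

For independent exponential variables, the minimum is exponential with the sum of the rates, and it is independent of the difference. By this fact and lack of memory, every peak flips at the required rate. For the same reason the lengths remain independent, with their stated laws, given the history of $\eta$.

All peaks descend at the same speed. A flip creates peaks only at the two neighboring vertices, and these are no higher than the peak that flips. Exchanging two steps of the same sign changes the height of no peak. So the highest point changes vertex only when it flips itself, and it then moves across the step that has vanished.

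If the highest point is the peak 21, its down step cannot vanish first, because the end of the next up step would then be higher. So it moves away from the 1. The same holds for the peak 10. $\square$

**LEMMA 10.** *Almost surely, the highest point at time $t$ is at position $(1-2z)t+o(t)$.*

PROOF. By exponential bounds and the Borel–Cantelli lemma, the increment of the path between $0$ and $x$ is $H_z(t,x)-H_z(t,0)+o(t+|x|)$, uniformly in $x$. By the Poisson bounds, $H_z(t,x)\le Ct-\gamma|x|$ for large $t$ and all $x$, with constants $C,\gamma>0$. Also $H_z(t,0)\ge-Ct$. So, for $K$ large, it is enough to consider $x=\xi t$ with $|\xi|\le K/2$.

Put $p(\xi)=-n_2(t,[\xi t])/t$. Then

$$-\frac{H_z(t,[\xi t])}t-1=\frac{p(\xi)-z(1-z-\xi)}{z(1-z)}+o(1). \tag{14}$$

For each $z'\in\,]\rho',\lambda'[$, the function $H_{z'}(0,\cdot)$ is bounded above on $\mathbb Z$. So Proposition 4(b) and (12) give

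$$p(\xi)\ge z'(1-z'-\xi)-o(1).$$

The numerator in (14) is therefore at least $(z'-z)(1-z-z'-\xi)-o(1)$. Taking $z'$ slightly above or below $z$, we see that it is bounded away from zero outside any neighborhood of $\xi=1-2z$.

At $\xi=1-2z$ we have $p(\xi)\ge z^2-o(1)$. Proposition 4(a) with $y=0$ gives $\Gamma(p(\xi),p(\xi)+\xi)\le1+o(1)$. Hence $p(\xi)\to z^2$, and the numerator tends to zero. This locates the maximum. $\square$

PROOF OF THEOREM 2. We use Lemma 8 and the strict convexity of $f$.

(i) If $\lambda'\le\rho'$, both numbers lie in $]0,1[$, so (13) holds. It forces $\lambda'\le z_0\le\rho'$. Thus $\lambda'$ and $\rho'$ are the two roots of $f=1$, counted with multiplicity. This gives

$$p=\lambda'\rho',\qquad q=(1-\lambda')(1-\rho'), \tag{15}$$

and $X(t)/t\to q-p=1-\lambda'-\rho'$.

(ii) If $\rho'<\lambda'$, then (13) forces $z_0\in[\rho',\lambda']$ and $(p,q)=(z_0^2,(1-z_0)^2)$. So in the first alternative of Lemma 8, all limit points of $X(t)/t$ lie in $[1-2\lambda',1-2\rho']$.

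Let $\mathcal E_z$ be the event that the highest point starts to the left of the 1. By Lemmas 9 and 10,

$$\liminf_{t\to\infty}\frac{X(t)}t\ge1-2z\ \text{ on }\mathcal E_z,\qquad\limsup_{t\to\infty}\frac{X(t)}t\le1-2z\ \text{ off }\mathcal E_z.$$

So, almost surely, for no rational $z\in\,]\rho',\lambda'[$ does $1-2z$ lie strictly between the lower and upper limits. Hence $U$ exists, and

$$\mathbb P(U>1-2z)\le\mathbb P(\mathcal E_z)\le\mathbb P(U\ge1-2z).$$

It remains to compute $\mathbb P(\mathcal E_z)$. To the right of the 1, the initial path is a random walk. Its steps go up, with rate $z$, with probability $\rho$, and otherwise go down, with rate $1-z$. Their moment generating function equals $1$ at $z-\rho$, and overshoots are exponential with rate $z$. By optional stopping, the supremum of this walk exceeds $s\ge0$ with probability $(\rho/z)e^{-(z-\rho)s}$.

So the highest point on the right, measured from the valley at the 1, has the law of the right side of the inequality in (5). The left side is symmetric and independent of it. Thus $\mathbb P(\mathcal E_z)=\varphi(z)$, and (5) follows because $\varphi$ is continuous.

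As $z\downarrow\rho'$, we have $\varphi(z)\to0$ unless $\rho=0$ and $\alpha>1$. In that case

$$1-\varphi(0+)=\frac\beta{\alpha+\beta-1}\cdot\frac{\lambda\alpha}{\lambda+\alpha-1}.$$

Until the 1 is first overtaken, the number of holes between it and the leading 2 increases at rate $\alpha$ and, when positive, decreases at rate $1$. When this number is zero, overtaking occurs at rate $\beta$. Starting from $k$ holes, overtaking therefore has probability $\alpha^{-k}\beta/(\alpha+\beta-1)$. Averaging with the weights $\lambda(1-\lambda)^k$ gives $\mathbb P(i\equiv0)=\varphi(0+)$. So all the mass $\varphi(0+)$ sits at $U=\alpha$. The other endpoint is symmetric. $\square$

**REMARK.** Let $\lambda=1$, $\rho=0$ and $\alpha+\beta<1$. By (15), a single 1 at the origin gives $-h_2(1,\alpha-\beta)=\beta(1-\alpha)$. Without it, Rost's theorem gives the strictly larger value $(1-\alpha+\beta)^2/4$. The two sequences of initial conditions have the same $g$, so the set $\Sigma$ cannot be omitted from Theorem 1.

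## References

[1] AGGARWAL, A., CORWIN, I. and GHOSAL, P. (2023). The ASEP speed process. *Adv. Math.* **422**. arXiv:2204.05395.

[2] ARNDT, P. F., HEINZEL, T. and RITTENBERG, V. (1998). Spontaneous breaking of translational invariance in one-dimensional stationary states on a ring. *J. Phys. A* **31** L45–L51.

[3] BAHADORAN, C., GUIOL, H., RAVISHANKAR, K. and SAADA, E. (2010). Strong hydrodynamic limit for attractive particle systems on $\mathbb Z$. *Electron. J. Probab.* **15** 1–43.

[4] BALÁZS, M., CATOR, E. and SEPPÄLÄINEN, T. (2006). Cube root fluctuations for the corner growth model associated to the exclusion process. *Electron. J. Probab.* **11** 1094–1132.

[5] CANTINI, L. (2008). Algebraic Bethe ansatz for the two species ASEP with different hopping rates. *J. Phys. A* **41** 095001.

[6] CANTINI, L. and ZAHRA, A. (2022). Hydrodynamic behavior of the two-TASEP. *J. Phys. A* **55**. arXiv:2201.11982.

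[7] CANTINI, L. and ZAHRA, A. (2025). Single impurity in the totally asymmetric simple exclusion process. *J. Stat. Mech.*

[8] CATOR, E. and PIMENTEL, L. P. R. (2013). Busemann functions and the speed of a second class particle in the rarefaction fan. *Ann. Probab.* **41** 2401–2425.

[9] DERRIDA, B. and EVANS, M. R. (1999). Bethe ansatz solution for a defect particle in the asymmetric exclusion process. *J. Phys. A* **32** 4833–4850.

[10] FERRARI, P. A. and KIPNIS, C. (1995). Second class particles in the rarefaction fan. *Ann. Inst. H. Poincaré Probab. Statist.* **31** 143–154.

[11] FERRARI, P. A. and PIMENTEL, L. P. R. (2005). Competition interfaces and second class particles. *Ann. Probab.* **33** 1235–1254.

[12] FRITZ, J. and TÓTH, B. (2004). Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas. *Comm. Math. Phys.* **249** 1–27.

[13] MALLICK, K. (1996). Shocks in the asymmetry exclusion model with an impurity. *J. Phys. A* **29** 5375–5386.

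[14] MOUNTFORD, T. and GUIOL, H. (2005). The motion of a second class particle for the TASEP starting from a decreasing shock profile. *Ann. Appl. Probab.* **15** 1227–1259.

[15] PETROV, L. and SAENZ, A. (2022). Mapping TASEP back in time. *Probab. Theory Related Fields* **182** 481–530.

[16] REZAKHANLOU, F. (1991). Hydrodynamic limit for attractive particle systems on $\mathbb Z^d$. *Comm. Math. Phys.* **140** 417–448.

[17] ROST, H. (1981). Nonequilibrium behaviour of a many particle process: Density profile and local equilibria. *Z. Wahrsch. Verw. Gebiete* **58** 41–53.

[18] SEPPÄLÄINEN, T. (1999). Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion process. *Ann. Probab.* **27** 361–415.

[19] SEPPÄLÄINEN, T. and KRUG, J. (1999). Hydrodynamics and platoon formation for a totally asymmetric exclusion model with particlewise disorder. *J. Statist. Phys.* **95** 525–567.

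[20] TÓTH, B. and VALKÓ, B. (2003). Onsager relations and Eulerian hydrodynamic limit for systems with several conservation laws. *J. Statist. Phys.* **112** 497–521.

[21] WEBER, R. R. (1979). The interchangeability of $\cdot/M/1$ queues in series. *J. Appl. Probab.* **16** 690–695.
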